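\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}_2}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}

\title{Diffusion-Controlled Growth of a Crystal from a Point:\\ Classification of the Shape-Preserving Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a bounded crystal that grows from a point into a uniformly supercooled liquid without changing its shape. In 1959, Ham showed that ellipsoids can grow in this way. We determine all such solutions of the Stefan problem, in every dimension $n\ge2$ and without any regularity assumption. They correspond one-to-one to the positive, two-homogeneous functions $p$ for which $\Delta p+\beta$ is the indicator function of a cone, where $\beta$ is the Stefan number. It follows that a crystal which surrounds its nucleus, or is convex, is one of Ham's ellipsoids. However, Ham's list is not complete: for every $\beta\in(0,1)$ there are infinitely many other crystals, whose interface is real analytic except at the nucleus. For $n\ge3$ we also prove that a bounded crystal which eventually freezes all of the liquid converges to a growing ellipsoid, whether or not it preserves its shape.
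\end{abstract}

\section{Introduction}

Since the middle of the last century, much of the theory of diffusion-controlled growth has been built on a short list of exact solutions of the Stefan problem. These solutions describe the freezing of a supercooled melt as well as the growth of a precipitate from a supersaturated solution, and they are the base states of the theory of morphological instability \cite{MullinsSekerka}. Among them, a special role is played by the \emph{shape-preserving} solutions, in which the solid emerges from a single point, the nucleus, and occupies the region $\sqrt t\,\Omega$ at time $t$.

When surface tension is neglected, the only parameter of the problem is the Stefan number $\beta$, which measures the undercooling of the liquid far from the crystal. Zener \cite{Zener} and Frank \cite{Frank} found the spherical solution, which exists for $0<\beta<1$. In \cite{Ham}, Ham separates variables in confocal coordinates and shows that an ellipsoid of any eccentricity can preserve its shape. Horvay and Cahn \cite{HorvayCahn} treat such solutions alongside paraboloidal dendrites, and Howison \cite{Howison88} gives a systematic account of similarity solutions with quadric interfaces. In all of these works the interface turns out to be a quadric because of the ansatz that is made, so they do not tell us whether other shapes are possible.

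More is known in the quasi-static approximation, in which the heat equation is replaced by Laplace's equation. There, Howison \cite{Howison86} and DiBenedetto and Friedman \cite{DF86} show that only an elliptical, respectively ellipsoidal, bubble can expand to fill the whole space. This is a form of Dive's converse \cite{Dive} to Newton's theorem on ellipsoidal shells. In the plane, the quasi-static model also has self-similar fingers that grow within a sector, see Thom\'e, Rabaud, Hakim and Couder \cite{Thome}, Ben Amar \cite{BenAmar} and Tu \cite{Tu}. These fingers are obtained by conformal mapping, a tool that is lost when the time derivative is restored or the dimension is raised.

This article is concerned with the full time-dependent problem, in any dimension $n\geq 2$. We answer the following two questions, which to the best of our knowledge have remained open.
\begin{enumerate}
\item Are Ham's ellipsoids the only bounded shape-preserving solutions?
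\item If they are not, what are all the others?
\end{enumerate}
The answer to the first question is yes if the crystal surrounds its nucleus, and no in general. The other crystals are cut by `fjords', that is, by cones of liquid which reach down to the nucleus and never freeze. We characterise the cones that can occur, and for each of them we parametrise all corresponding crystals.

Our main tool is an obstacle problem for the time integral of the temperature. This transformation goes back to Baiocchi \cite{Baiocchi} and Duvaut \cite{Duvaut}. For a supercooled liquid one integrates towards the final state, and the idea of constructing solutions from that state appears in DiBenedetto and Friedman \cite{DF84} and in Kim and Kim \cite{KimKim}. Identifying ellipsoids through the uniqueness of solutions to an obstacle problem is the strategy of \cite{DF86}. What we add is that, for a shape-preserving solution, the final state solves a \emph{linear} equation on the unit sphere, and that every positive solution of this equation is attained.

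The article is arranged as follows. In Section \ref{sec:formulation} we state the physical problem and convert it into an obstacle problem. The classification is obtained in two steps in Section \ref{sec:classification}, and is summarised in Theorem \ref{thm:classification}. In Section \ref{sec:shapes} we use it to characterise Ham's ellipsoids (Theorem \ref{thm:ellipsoid}), to prove that the interface is analytic (Theorem \ref{thm:regularity}) and to exhibit classical solutions that are not ellipsoids (Theorem \ref{thm:fjords}). In Section \ref{sec:largetime} we drop the assumption of self-similarity and show that complete freezing leads to an ellipsoid at large times (Theorem \ref{thm:largetime}). Three auxiliary lemmas are proved in the appendices.

\section{The obstacle problem for a growing crystal}\label{sec:formulation}

\subsection{Statement of the physical problem}

Throughout, $n\ge2$. We write $\chi_A$ for the indicator function of a set $A$, $|A|$ for its measure, $B_r(x)$ for an open ball and $\Sph$ for the unit sphere in $\R^n$. A \emph{cone} is a measurable set that is invariant under all dilations about the origin. The exponent $q$ stands for an arbitrary number in $(1,\infty)$, so that functions in $W^{2,q}_{\loc}$ have H\"older continuous gradients.

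Let the solid occupy the set $S(t)\subset\R^n$ at time $t$, and let it be at the melting temperature $T_m$. We describe the temperature $T$ by the undercooling $\theta=c(T_m-T)/L$, where $c$ is the specific heat and $L$ the latent heat, and we scale lengths so that the diffusivity is one. The motion is then governed by
\begin{equation}\label{eq:stefan}
\partial_t\theta=\Delta\theta\ \text{ outside } \overline{S(t)},\qquad \theta=0\ \text{ and }\ V=\partial_\nu\theta\ \text{ on }\partial S(t),
\end{equation}
where $\nu$ is the normal pointing into the liquid and $V$ is the normal velocity of the interface. Far away, $\theta$ tends to the Stefan number $\beta>0$. For $S(t)=\sqrt t\,\Omega$ and $\theta(x,t)=\Theta(x/\sqrt t)$ this becomes
\begin{align}
\Delta\Theta+\tfrac12x\cdot\nabla\Theta&=0 &&\text{in }\R^n\setminus\overline\Omega,\label{eq:sim1}\\
\Theta=0,\qquad \partial_\nu\Theta&=\tfrac12\,x\cdot\nu &&\text{on }\partial\Omega,\label{eq:sim2}\\
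\Theta&\to\beta &&\text{as }|x|\to\infty.\label{eq:sim3}
\end{align}
As we do not wish to assume anything about the interface, we extend $\theta$ by zero to the solid and use the enthalpy form $\partial_t(\theta+\chi_S)=\Delta\theta$ of \eqref{eq:stefan}. The initial value of $\theta+\chi_S$ is denoted by $h$.

\begin{definition}\label{def:solution}
Let $h\in L^\infty(\R^n)$ be equal to $\beta>0$ outside some ball. A \emph{solution} consists of a function $\theta\in L^\infty(\R^n\times(0,\infty))$ and a measurable set $S\subset\R^n\times(0,\infty)$ such that
\begin{enumerate}
\item the sections $S(t)$ are measurable and bounded, they increase with $t$, and they are not all null sets;
\item $\theta\ge0$ almost everywhere, and $\theta=0$ almost everywhere on $S$;
\item for all $\varphi\in C_c^\infty(\R^n\times[0,\infty))$ we have
\begin{equation}\label{eq:weak}
\int_0^\infty\!\!\int_{\R^n}\big[(\theta+\chi_S)\,\partial_t\varphi+\theta\,\Delta\varphi\big]\,dx\,dt+\int_{\R^n}h\,\varphi(\cdot,0)\,dx=0.
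\end{equation}
\end{enumerate}
The solution is \emph{shape-preserving} if $h\equiv\beta$, $S(t)=\sqrt t\,\Omega$ and $\theta(x,t)=\Theta(x/\sqrt t)$. In this case we call $\Omega$ a \emph{crystal}. Solutions that differ only on null sets are identified.
\end{definition}

For a shape-preserving solution, the sets $S(t)$ increase precisely when $\Omega$ is star-shaped, in the sense that $\lambda\Omega\subset\Omega$ for $0<\lambda<1$. The origin need not be an interior point of $\Omega$.

\begin{remark}[Classical solutions]
Suppose that $\Omega$ is a bounded $C^1$ domain and that $\Theta$ solves \eqref{eq:sim1}--\eqref{eq:sim3} and is $C^1$ up to the boundary. The maximum principle gives $0\le\Theta\le\beta$. Hence $x\cdot\nu\ge0$ by \eqref{eq:sim2}, so $\Omega$ is star-shaped, and \eqref{eq:weak} follows from Green's theorem. Classical solutions are therefore covered by Definition \ref{def:solution}.
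\end{remark}

\subsection{Reformulation as an obstacle problem}

\begin{definition}\label{def:potential}
Let $A\subset\R^n$ be measurable. An \emph{$A$-potential} is a continuous function $u\ge0$ on $\R^n\times[0,\infty)$ such that $u(x,t)-u(x,0)$ is bounded on every strip $\R^n\times[0,T]$, the derivatives $\partial_tu$, $\nabla u$ and $\nabla^2u$ belong to $L^q_{\loc}(\R^n\times(0,\infty))$, and
\begin{equation}\label{eq:obstacle}
\partial_tu-\Delta u=-\chi_A\,\chi_{\{u>0\}}\quad\text{almost everywhere.}
\end{equation}
\end{definition}

By Lemma \ref{lem:comparison}, an $A$-potential is determined by $A$ and its initial values. We now attach such a function to every solution. Let
\[
S_\infty=\bigcup_{t>0}S(t)
\]
be the region that eventually freezes.

\begin{lemma}\label{lem:potential}
Let $(\theta,S)$ be a solution. Then the integrals
\begin{equation}\label{eq:pu}
p(x)=\int_0^\infty\theta(x,s)\,ds,\qquad u(x,t)=\int_t^\infty\theta(x,s)\,ds
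\end{equation}
converge almost everywhere and have continuous representatives with the following properties.
\begin{enumerate}
\item We have $p\in W^{2,q}_{\loc}(\R^n)$, $0\le p\le C(1+|x|^2)$ and $\Delta p=\chi_{S_\infty}-h$.
\item The function $u$ is an $S_\infty$-potential with $u(\cdot,0)=p$, and $u(\cdot,t)\to0$ locally uniformly as $t\to\infty$.
\item Almost everywhere,
\begin{equation}\label{eq:recover}
\theta=-\partial_tu\qquad\text{and}\qquad\chi_S=\chi_{S_\infty}\,\chi_{\{u=0\}}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v(x,t)=\int_0^t\theta(x,s)\,ds$. Given $\zeta\in C_c^\infty(\R^n\times(0,\infty))$, we insert $\varphi(x,t)=-\int_t^\infty\zeta(x,s)\,ds$ into \eqref{eq:weak} and obtain
\begin{equation}\label{eq:v}
\Delta v=\theta+\chi_S-h
\end{equation}
in the sense of distributions. Thus \eqref{eq:v} holds in $\R^n$ for almost every fixed $t$. Its right-hand side is bounded by a constant $M$, and $t\mapsto v(\cdot,t)$ is Lipschitz continuous in $L^\infty$, so $|\Delta v(\cdot,t)|\le M$ for every $t$. In particular $v(\cdot,t)\in W^{2,q}_{\loc}$. We use its continuous representative. Then $v$ is jointly continuous and non-negative, and it is non-decreasing and uniformly Lipschitz in $t$.

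Choose $T$ with $|S(T)|>0$. For almost every $x\in S(T)$ we have $\theta(x,s)=0$ for almost all $s>T$. Hence there is a point $x_*$ with $v(x_*,k)=v(x_*,T)$ for all integers $k>T$, and so $v(x_*,t)\le v(x_*,T)$ for all $t$. Harnack's inequality for Poisson's equation \cite[Theorems 8.17 and 8.18]{GT} now yields
\[
\sup_{B_r(x_*)}v(\cdot,t)\le C_n\big(v(x_*,T)+Mr^2\big)\qquad\text{for all }r,t>0.
\]
Therefore $v(\cdot,t)$ increases to a function $p\le C(1+|x|^2)$. By the interior $L^q$ estimates, $p\in W^{2,q}_{\loc}$ and the convergence is locally uniform. Moreover, $\theta$ is integrable over $K\times(0,\infty)$ for every ball $K$. So there are times $t_k\to\infty$ at which \eqref{eq:v} holds and for which $\theta(\cdot,t_k)\to0$ in $L^1(K)$. Passing to the limit gives $\Delta p=\chi_{S_\infty}-h$.

The function $u=p-v$ is continuous and non-negative, and it satisfies $\partial_tu=-\theta$ and
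\begin{equation}\label{eq:ueq}
\partial_tu-\Delta u=\chi_S-\chi_{S_\infty}.
\end{equation}
Since the sets $S(t)$ increase, $u=0$ almost everywhere on $S$, that is, $\chi_S=0$ almost everywhere on $\{u>0\}$. On $\{u=0\}$, both $\partial_tu$ and $\Delta u$ vanish almost everywhere \cite[Lemma 7.7]{GT}, and \eqref{eq:ueq} shows that $\chi_S=\chi_{S_\infty}$ there. This proves \eqref{eq:recover}, and with it \eqref{eq:ueq} turns into \eqref{eq:obstacle}.
\end{proof}

\section{Classification of the shape-preserving solutions}\label{sec:classification}

For a shape-preserving solution, $S_\infty$ is the cone generated by $\Omega$. We denote it by $\C$ and call it the \emph{frozen cone}. We will show that the function $p$ of \eqref{eq:pu} is a complete invariant of the solution, and determine its range.

\subsection{Admissible functions}

\begin{definition}\label{def:admissible}
A function $p\in W^{2,q}_{\loc}(\R^n)$ is \emph{admissible} for $\beta$ if it is homogeneous of degree two, is positive away from the origin, and satisfies
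\begin{equation}\label{eq:admissible}
\Delta p=\chi_\C-\beta
\end{equation}
for some cone $\C$.
\end{definition}

Note that $p$ determines $\C$ up to a null set. If $f,g\in W^{2,q}_{\loc}(\R^n)$ are both homogeneous of degree two, then $f\partial_rg-g\partial_rf=0$ on $\Sph$, and Green's theorem gives
\begin{equation}\label{eq:green}
\int_{B_1(0)}(f\Delta g-g\Delta f)\,dx=0.
\end{equation}
We also need the operator
\begin{equation}
\LL=\Delta+\tfrac12\,x\cdot\nabla-1 .
\end{equation}
It arises because $u(x,t)=t\,U(x/\sqrt t)$ satisfies $(\partial_t-\Delta)u=-(\LL U)(x/\sqrt t)$. With the weight $w(x)=e^{|x|^2/4}$ it takes the divergence form $w\LL U=\operatorname{div}(w\nabla U)-wU$.

\subsection{First step: From a crystal to an admissible function}

\begin{lemma}\label{lem:first}
For a shape-preserving solution, \eqref{eq:sim3} holds and the function $p$ of \eqref{eq:pu} is admissible, with $\C$ the frozen cone. Two shape-preserving solutions with the same $\beta$ and the same $p$ coincide.
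\end{lemma}

\begin{proof}
The substitution $s\mapsto\lambda^2s$ in \eqref{eq:pu} gives $p(\lambda x)=\lambda^2p(x)$, and \eqref{eq:admissible} is part 1 of Lemma \ref{lem:potential}. Since $\Omega$ is bounded, $S$ does not meet some neighbourhood of $\Sph\times\{0\}$. By \eqref{eq:weak}, the function $\theta-\beta$, extended by zero to $t<0$, solves the heat equation in this neighbourhood in the sense of distributions. It is therefore smooth there. Hence $\theta\to\beta$ uniformly near $\Sph$ as $t\to0$. This proves \eqref{eq:sim3} and shows that $p>0$ on $\Sph$.

Finally, $p$ determines $\C$ by \eqref{eq:admissible}, hence $u$ by Lemma \ref{lem:comparison}, and hence $\theta$ and $S$ by \eqref{eq:recover}.
\end{proof}

\subsection{Second step: From an admissible function to a crystal}

Let us now fix an admissible function $p$, together with its cone $\C$. We begin by constructing the profile of the corresponding potential.

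\begin{lemma}\label{lem:profile}
There is a function $U\in W^{2,q}_{\loc}(\R^n)$ such that
\begin{equation}\label{eq:profile}
U\ge0,\qquad p-\beta\le U\le p,\qquad \LL U=\chi_\C\,\chi_{\{U>0\}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=\beta-p$. Its positive part $\psi_+$ has compact support, because $p>0$ on $\Sph$. By homogeneity $\LL p=\Delta p$, and therefore $-\LL\psi=\chi_\C$. On the Hilbert space of all $W\in H^1_{\loc}(\R^n)$ with $\int(|\nabla W|^2+W^2)\,w\,dx<\infty$, consider
\[
J(W)=\int_{\R^n}\Big(\tfrac12|\nabla W|^2+\tfrac12W^2+\chi_\C\,(\psi-W)_+\Big)\,w\,dx .
\]
This functional is strictly convex, coercive and, by Fatou's lemma, lower semicontinuous. It is finite at $W=0$. Thus it has a unique minimiser $W$. As $\psi\le\beta$, neither $W_+$ nor $\min(W,\beta)$ has a larger value of $J$ than $W$. Hence $0\le W\le\beta$.

Compare $W$ with $W\pm\varepsilon\eta$, where $0\le\eta\in C_c^\infty(\R^n)$, and let $\varepsilon\to0^+$. This gives
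\begin{equation}\label{eq:EL}
\chi_\C\,\chi_{\{W<\psi\}}\le-\LL W\le\chi_\C\,\chi_{\{W\le\psi\}}
\end{equation}
in the sense of distributions. So $\LL W$ is a bounded function and $W\in W^{2,q}_{\loc}$.

Set $U=W-\psi$, so that $p-\beta\le U\le p$. The open set $\{U<0\}$ is bounded, and $\LL U=0$ on it by \eqref{eq:EL}. By the maximum principle this set is empty. On $\{U>0\}$, \eqref{eq:EL} gives $\LL W=0$, that is, $\LL U=\chi_\C$. On $\{U=0\}$ we have $\LL U=0$ almost everywhere.
\end{proof}

\begin{lemma}\label{lem:second}
With $U$ as in Lemma \ref{lem:profile}, the pair
\begin{equation}\label{eq:construction}
\Omega=\C\cap\{U=0\},\qquad\Theta=\tfrac12\,x\cdot\nabla U-U
\end{equation}
defines a shape-preserving solution, and $0\le\Theta\le\beta$. The functions that \eqref{eq:pu} attaches to this solution are $p$ and $t\,U(x/\sqrt t)$.
\end{lemma}

\begin{proof}
Let $u(x,t)=t\,U(x/\sqrt t)$ and $u(\cdot,0)=p$. By \eqref{eq:profile} we have $p-\beta t\le u\le p$, and $u$ is a $\C$-potential. So is $u(x,t+\tau)$ for every $\tau>0$. Applying Lemma \ref{lem:comparison} to these two potentials, in both orders, we find
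\begin{equation}\label{eq:monotone}
0\le u(x,t)-u(x,t+\tau)\le\beta\tau .
\end{equation}
Consequently $\theta=-\partial_tu=\Theta(x/\sqrt t)$ takes its values in $[0,\beta]$, and the sets $S(t)=\sqrt t\,\Omega=\C\cap\{u(\cdot,t)=0\}$ increase. They are bounded, since $\Omega\subset\{p\le\beta\}$. At a zero of $U$ the gradient vanishes as well, so $\Theta=0$ on $\Omega$.

The function $v=p-u$ satisfies $v(\cdot,0)=0$ and $\partial_tv=\theta$. By \eqref{eq:admissible} and \eqref{eq:obstacle},
\[
\Delta v=(\chi_\C-\beta)-(-\theta+\chi_\C-\chi_S)=\theta+\chi_S-\beta .
\]
Multiplying by $\partial_t\varphi$ and integrating by parts, we obtain \eqref{eq:weak} with $h\equiv\beta$. If $\Omega$ were a null set, then $v-\beta t$ would solve the heat equation, be bounded on strips and vanish initially. This would give $v=\beta t$, whereas $v(0,t)\le p(0)=0$. Hence $|\Omega|>0$, and we have a shape-preserving solution.

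It remains to rule out that part of $\C$ stays liquid for ever. Let $\C'\subset\C$ be the frozen cone of our solution and let $p'=\int_0^\infty\theta\,ds$. By Lemma \ref{lem:first}, $p'$ is admissible with cone $\C'$. The function
\[
g=p-p'=\lim_{t\to\infty}u(\cdot,t)
\]
is non-negative and homogeneous of degree two. It vanishes on $\C'$, and $\Delta g=\chi_{\C\setminus\C'}$. Thus \eqref{eq:green}, with $f=p'$, reads
\[
\int_{B_1(0)}\big(p'\,\chi_{\C\setminus\C'}+\beta g\big)\,dx=0 .
\]
Both terms are non-negative, so $g=0$. Therefore $p'=p$ and $u=\int_t^\infty\theta\,ds$.
\end{proof}

Lemmas \ref{lem:first} and \ref{lem:second} together give our main result.

\begin{theorem}[Classification]\label{thm:classification}
Let $n\ge2$ and $\beta>0$. The formula
\[
p(x)=\int_0^\infty\Theta(x/\sqrt t)\,dt
\]
defines a bijection from the set of shape-preserving solutions with Stefan number $\beta$ onto the set of functions that are admissible for $\beta$. The cone in \eqref{eq:admissible} is the frozen cone of the solution, and the inverse map is given by \eqref{eq:profile} and \eqref{eq:construction}.
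\end{theorem}

\subsection{The possible frozen cones}

Let $\Delta_\Sph$ be the Laplace--Beltrami operator on $\Sph$, and let $\HH$ be the space of spherical harmonics of degree two. This space is the kernel of $\Delta_\Sph+2n$ and has dimension $n(n+1)/2-1$.

\begin{corollary}\label{cor:cones}
Let $\C$ be a cone and $\Sigma=\C\cap\Sph$. If $\chi_\Sigma$ is not orthogonal to $\HH$, then $\C$ is not the frozen cone of any crystal. Otherwise, choose a solution $f$ of $(\Delta_\Sph+2n)f=\chi_\Sigma$ and put
\begin{equation}
\beta_*(\C)=2n\,\sup_{Y\in\HH}\ \min_{\Sph}\,(f+Y).
\end{equation}
Then $\C$ is the frozen cone of a crystal with Stefan number $\beta$ if, and only if, $0<\beta<\beta_*(\C)$. These crystals are parametrised by the open convex set
\[
\{Y\in\HH\ |\ f+Y>\beta/(2n)\text{ on }\Sph\}.
\]
Moreover, $\beta_*(\C)\le|\Sigma|/|\Sph|$. In particular, there are no crystals with $\beta\ge1$.
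\end{corollary}

\begin{proof}
Write $p=r^2\tilde f(\omega)$ with $r=|x|$ and $\omega\in\Sph$. Then \eqref{eq:admissible} is equivalent to $(\Delta_\Sph+2n)\tilde f=\chi_\Sigma-\beta$. By the Fredholm alternative, this equation is solvable exactly when $\chi_\Sigma\perp\HH$, and its solutions are then $\tilde f=f+Y-\beta/(2n)$ with $Y\in\HH$. They belong to $W^{2,q}(\Sph)$, so that $p\in W^{2,q}_{\loc}(\R^n)$. Thus $p$ is admissible precisely when $\tilde f>0$, and Theorem \ref{thm:classification} applies. The bound on $\beta_*$ holds because the mean value of $2n(f+Y)$ is $|\Sigma|/|\Sph|$.
\end{proof}

\section{Ellipsoids and crystals with fjords}\label{sec:shapes}

\subsection{Characterisation of Ham's solutions}\label{subsec:ham}

We first write the solutions of \cite{Ham} in terms of their potentials. Given semi-axes $a_1,\dots,a_n>0$, define for $\sigma\ge0$
\begin{equation}\label{eq:mrho}
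m(x,\sigma)=\sum_{j=1}^n\frac{x_j^2}{a_j^2+4\sigma},\qquad\rho(\sigma)=e^{-\sigma}\prod_{j=1}^n\Big(1+\frac{4\sigma}{a_j^2}\Big)^{-1/2},
\end{equation}
and let $E=\{m(\cdot,0)\le1\}$. For $x\notin E$, let $\lambda(x)>0$ be the root of $m(x,\lambda)=1$, and let $\lambda=0$ on $E$. Set
\begin{equation}\label{eq:ham}
U_E(x)=\int_0^\infty\big(m(x,\sigma)-1\big)_+\,\rho(\sigma)\,d\sigma,\qquad Q_E(x)=\int_0^\infty m(x,\sigma)\rho(\sigma)\,d\sigma,\qquad\beta_E=\int_0^\infty\rho(\sigma)\,d\sigma .
\end{equation}

\begin{lemma}\label{lem:ham}
The function $u_E(x,t)=t\,U_E(x/\sqrt t)$ is an $\R^n$-potential with initial values $Q_E$. The profile $U_E$ vanishes on $E$, and for some $c>0$ we have
\begin{equation}\label{eq:hambounds}
U_E\ge c\,\dist(\cdot,E)^2,\qquad 0\le U_E-Q_E+\beta_E\le e^{-\lambda},\qquad \tfrac12\,x\cdot\nabla U_E-U_E=\int_0^{\lambda}\rho\,d\sigma .
\end{equation}
All of this is true for $n=1$ as well.
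\end{lemma}

\begin{proof}
From \eqref{eq:mrho} we read off $\partial_\sigma m=-|\nabla m|^2$ and $-\rho'=(1+\Delta m)\rho$. The first identity implies that $\nabla m(x,\lambda)\cdot\nabla\lambda=1$ outside $E$. Since $U_E=\int_0^\lambda(m-1)\rho\,d\sigma$, the gradient $\nabla U_E=\int_0^\lambda\nabla m\,\rho\,d\sigma$ is locally Lipschitz, and outside $E$ we have
\[
\Delta U_E=\int_0^\lambda\Delta m\,\rho\,d\sigma+\rho(\lambda)=1-\int_0^\lambda\rho\,d\sigma .
\]
The last formula in \eqref{eq:hambounds} follows from $x\cdot\nabla m=2m$. Adding the two, we find $\LL U_E=1$ outside $E$, where $U_E>0$. As $m-1\le(m-1)_+\le m$, we also have $Q_E-\beta_E\le U_E\le Q_E$. Thus $u_E$ is an $\R^n$-potential with initial values $Q_E$.

Next, $U_E-Q_E+\beta_E=\int_\lambda^\infty(1-m)\rho\,d\sigma\le e^{-\lambda}$. Finally, $U_E$ is smooth up to $\partial E$ from the outside, with $U_E=|\nabla U_E|=0$ and $\partial_\nu^2U_E=1$ on $\partial E$. It is positive outside $E$ and grows quadratically, which gives the first bound.
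\end{proof}

By Lemma \ref{lem:axes}, every positive definite quadratic form $Q$ with $\Delta Q<1$ is, after a rotation, one of the forms $Q_E$. This is all that we need in order to recognise the ellipsoids.

\begin{theorem}[Rigidity]\label{thm:ellipsoid}
Suppose that a shape-preserving solution has one of the following properties:
\begin{enumerate}
\item almost every point of $\R^n$ eventually freezes;
\item $\Omega$ contains a neighbourhood of the origin;
\item $\Omega$ is convex;
\item $\Omega$ is a domain with $C^1$ boundary.
\end{enumerate}
Then, up to a rotation and a null set, $\Omega$ is an ellipsoid $E$ centred at the origin, $\beta=\beta_E$, and $\Theta=\int_0^{\lambda}\rho\,d\sigma$.
\end{theorem}

\begin{proof}
Assume property 1. Then $p-(1-\beta)|x|^2/(2n)$ is harmonic in $\R^n$ and homogeneous of degree two. So $p$ is a positive definite quadratic form with $\Delta p=1-\beta$. By Lemma \ref{lem:axes} we may rotate the coordinates so that $p=Q_E$ and $\beta=\beta_E$ for some $E$. Lemmas \ref{lem:potential}, \ref{lem:ham} and \ref{lem:comparison} now give $u=u_E$, and the claim follows from \eqref{eq:recover} and \eqref{eq:hambounds}.

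Property 2 implies property 1. For the other two, observe that a frozen cone is never contained in a half-space $\{x\cdot e\le0\}$, where $e\in\Sph$. Indeed, $g=(x\cdot e)_+^2$ would vanish on $\C$, and we would have
\[
p\Delta g-g\Delta p=2p\,\chi_{\{x\cdot e>0\}}+\beta g,
\]
in contradiction to \eqref{eq:green}. If $\Omega$ is convex, then so is $\C$, and a convex cone that lies in no such half-space is all of $\R^n$. If $\Omega$ is a $C^1$ domain that does not contain the origin, then the origin lies on $\partial\Omega$, as $\Omega$ is star-shaped. For the same reason $\Omega$, and hence $\C$, lies on one side of the tangent hyperplane at the origin. We have just excluded this, so property 4 implies property 2.
\end{proof}

\subsection{Regularity of the interface}

We now show that the crystals of Theorem \ref{thm:classification} are classical solutions whenever their frozen cone is smooth. Throughout this subsection, $U$, $\Omega$ and $\Theta$ are given by \eqref{eq:profile} and \eqref{eq:construction}, and $\C$ is open. The set $Z=\{U=0\}$ is compact and contains the origin. By \eqref{eq:monotone} it is star-shaped.

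The next lemma excludes cusps. Its proof adapts a barrier argument of Caffarelli \cite{Caffarelli98}.

\begin{lemma}\label{lem:cone}
Let $x_0\in\C\cap Z$ with $x_0\ne0$. Then $Z$ contains a truncated open cone with vertex $x_0$ and axis $-x_0$.
\end{lemma}

\begin{proof}
The open set $\{U>0\}$ is connected, because each of its points is joined within it, by an outward ray, to the exterior of a large ball. In this set $\Theta$ solves \eqref{eq:sim1}, by \eqref{eq:weak}. It is continuous and non-negative, and it tends to $\beta$ at infinity. By the strong maximum principle, $\Theta>0$ wherever $U>0$.

Choose $r>0$ such that the closed ball $B=\overline{B_{2r}(x_0)}$ lies in $\C$, and let $\mathcal M=\LL+\frac12$. In $\C\cap\{U>0\}$ the function $U$ is smooth and $\LL U=1$. Hence, for every unit vector $e$, we have there
\begin{equation}\label{eq:M}
\mathcal M\,\partial_eU=0,\qquad\mathcal M\Theta=-\tfrac12\Theta\le0,\qquad\mathcal MU=1+\tfrac12U\ge1 .
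\end{equation}
Fix $\delta>0$ so small that $\delta\,\mathcal M_x|x-y|^2\le1$ for all $x,y\in B$. The compact set $\{x\in B\,|\ |\nabla U|+U\ge\delta r^2\}$ lies in $\{U>0\}$, so $\Theta$ is bounded away from zero on it. We can therefore choose $K>0$ so large that, for all $e\in\Sph$,
\[
z=K\Theta-\partial_eU-U\ge-\delta r^2\qquad\text{in }B.
\]
Let $y\in B_r(x_0)$ with $U(y)>0$. By \eqref{eq:M}, the function $\tilde z=z+\delta|x-y|^2$ satisfies $\mathcal M\tilde z\le0$ in $B_r(y)\cap\{U>0\}$. It is non-negative on $\partial B_r(y)$, and also on $Z$, where $z=0$. The zeroth-order coefficient of $\mathcal M$ is negative, so the maximum principle gives $z(y)=\tilde z(y)\ge0$. As $e$ is arbitrary, we conclude that
\[
|\nabla U|\le K\Theta\le\tfrac12K\,x\cdot\nabla U\qquad\text{in }B_r(x_0).
\]
With $\eta=\min(r,1/K)$ it follows that $\xi\cdot\nabla U(x)\ge(2/K-|\xi-x|)\,|\nabla U(x)|\ge0$ for all $x,\xi\in B_\eta(x_0)$. Since $U(x_0)=0$ and $U\ge0$, we obtain $U(x_0-s\xi)=0$ for all $\xi\in B_\eta(x_0)$ and $0<s<\eta/(|x_0|+\eta)$.
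\end{proof}

We will use two classical results on free boundaries. Let $U\ge0$ be a $W^{2,q}$ solution of $\Delta U=F\chi_{\{U>0\}}$ in a ball, where $F$ is positive and H\"older continuous, and let $\{U=0\}$ have positive density at a point $x_0\in\partial\{U>0\}$. By a theorem of Caffarelli \cite{Caffarelli77} (see also \cite{Blank}), the free boundary $\partial\{U>0\}$ is a $C^1$ hypersurface near $x_0$, and $U$ is $C^2$ up to it from the positive side. Suppose in addition that $U$ satisfies, on that side, a linear elliptic equation whose coefficients and right-hand side are analytic near $x_0$, and that the right-hand side does not vanish. Then the hypersurface is real analytic, by a theorem of Kinderlehrer and Nirenberg \cite{KN}.

\begin{theorem}[Regularity]\label{thm:regularity}
Let the frozen cone $\C\neq\R^n$ be open, and let it have $C^2$ boundary away from the origin. Then
\[
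\Omega=\{r\omega\ |\ \omega\in\C\cap\Sph,\ 0<r\le R(\omega)\},
\]
where $R$ is continuous on $\Sph$, zero outside $\C$, and positive and real analytic on $\C\cap\Sph$. The function $\Theta$ is continuous on $\R^n$. It satisfies \eqref{eq:sim1} and \eqref{eq:sim3}, and it satisfies \eqref{eq:sim2} classically on the analytic hypersurface $\partial\Omega\setminus\{0\}$.
\end{theorem}

\begin{proof}
Let $R(\omega)=\max\{r\ge0\,|\ r\omega\in Z\}$. This function is upper semicontinuous, since $Z$ is compact.

Outside $\overline\C$ we have $\LL U=0$. Each component of this open cone contains points at which $U\ge p-\beta>0$, so $U>0$ throughout, by the strong maximum principle. If $U$ vanished at a point of $\partial\C\setminus\{0\}$, Hopf's lemma would give $\nabla U\ne0$ there, which is impossible at a minimum. Hence $R=0$ outside $\C$, and $R$ is continuous at these points of $\Sph$.

Let $\omega\in\C\cap\Sph$. Since $u(\cdot,t)\to0$ locally uniformly, Lemma \ref{lem:nondeg} shows that $u(\omega,t)=0$ for large $t$. Thus $R(\omega)>0$. Near the free boundary point $x_0=R(\omega)\omega$ we have
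\[
\Delta U=(1-\Theta)\chi_{\{U>0\}},
\]
where $1-\Theta$ is H\"older continuous and at least $1-\beta>0$. By Lemma \ref{lem:cone}, $Z$ has positive density at $x_0$, and we have $\LL U=1$ on the positive side. The two results quoted above show that $\partial Z$ is analytic near $x_0$. It is transversal to the ray through $x_0$, again by Lemma \ref{lem:cone}. As $Z$ is star-shaped, $R$ is analytic near $\omega$.

On the interface $\nabla U=0$ and $\Delta U=1$, so the Hessian of $U$, taken from the liquid side, is $\nu\otimes\nu$. Differentiating \eqref{eq:construction}, we get $\nabla\Theta=\frac12(x\cdot\nu)\nu$, which is \eqref{eq:sim2}. Equations \eqref{eq:sim1} and \eqref{eq:sim3} were obtained in Lemmas \ref{lem:cone} and \ref{lem:first}.
\end{proof}

\subsection{Classical solutions that are not ellipsoids}

It remains to exhibit smooth cones that pass the test of Corollary \ref{cor:cones}.

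\begin{theorem}[Crystals with fjords]\label{thm:fjords}
Let $0<\beta<1$.
\begin{enumerate}
\item There is an $\varepsilon=\varepsilon(n,\beta)>0$ with the following property. Let $F\subset\Sph$ be the closure of a non-empty open set with $C^2$ boundary, and suppose that $|F|<\varepsilon$ and $\chi_F\perp\HH$. Then the cone over $\Sph\setminus F$ is the frozen cone of a family of crystals with Stefan number $\beta$ that has $n(n+1)/2-1$ parameters. One may take for $F$ the union of $2n$ small caps of equal radius, centred at the points $\pm e_j$.
\item Let $n=2$, $k\ge3$ and $0<\alpha<\pi/k$. Let $\C$ be the complement of $k$ equally spaced closed sectors of opening $2\alpha$. Then $\C$ is the frozen cone of a crystal with Stefan number $\beta$ if, and only if,
\begin{equation}\label{eq:petal}
\sin2\alpha<(1-\beta)\sin(2\pi/k).
\end{equation}
\end{enumerate}
All of these crystals are classical solutions in the sense of Theorem \ref{thm:regularity}, and none of them is an ellipsoid.
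\end{theorem}

\begin{proof}
For the first part, let $g\perp\HH$ solve $(\Delta_\Sph+2n)g=\chi_F$. The $L^n$ estimate and Sobolev's embedding on the $(n-1)$-dimensional sphere give $\max|g|\le C_n|F|^{1/n}$. In Corollary \ref{cor:cones} we may take $f=1/(2n)-g$. Hence $\beta_*\ge1-2nC_n|F|^{1/n}$, and this exceeds $\beta$ if $|F|$ is small. The union of caps is invariant under the signed permutations of the coordinates. The average of a harmonic quadratic form over this group is zero, so $\chi_F\perp\HH$ in this case.

For the second part, let $\vartheta$ be the polar angle, measured from the middle of one of the sectors. Put $\gamma=\pi/k-\alpha$ and $s=\sin(2\pi/k)$. Let $f$ be the even, $2\pi/k$-periodic function given by
\[
f(\vartheta)=\begin{cases}\dfrac{\sin2\gamma}{4s}\,\cos2\vartheta,&0\le\vartheta\le\alpha,\\[2ex]
\dfrac14-\dfrac{\sin2\alpha}{4s}\,\cos\big(2(\vartheta-\pi/k)\big),&\alpha\le\vartheta\le\pi/k.\end{cases}
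\]
Because $\sin(2\alpha+2\gamma)=s$, this function is $C^1$, and it solves $f''+4f=\chi_\Sigma$. It decreases on $[0,\pi/k]$, so its minimum is $(1-\sin(2\alpha)/s)/4$. This value is attained at $k\ge3$ equally spaced points, over which every $Y\in\HH$ sums to zero. Hence adding $Y$ cannot raise the minimum, and $\beta_*=1-\sin(2\alpha)/s$. This gives \eqref{eq:petal}.

Theorem \ref{thm:regularity} applies to all of these cones. An ellipsoidal crystal is convex, so by Theorem \ref{thm:ellipsoid} it is centred at the origin and its frozen cone has full measure. This is not the case here.
\end{proof}

\begin{remark}[Shape of the crystals]
The planar crystals of part 2 consist of $k$ analytic petals that meet at the nucleus. For $k=6$, for example, they exist whenever $\sin2\alpha<\frac{\sqrt3}2(1-\beta)$. They are counterparts, at finite Stefan number, of the quasi-static fingers of \cite{Thome,BenAmar,Tu}. For $n\ge3$, the caps of part 1 give a connected solid with $2n$ funnel-shaped pits, each of which ends at the nucleus.
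\end{remark}

\section{Large-time behaviour under complete freezing}\label{sec:largetime}

Property 1 of Theorem \ref{thm:ellipsoid} makes sense for every solution. We now show that, for $n\ge3$, it forces the solid to approach one of Ham's ellipsoids. The distance between the two tends to zero even without rescaling.

\begin{theorem}\label{thm:largetime}
Let $n\ge3$, and let $(\theta,S)$ be a solution in the sense of Definition \ref{def:solution} for which $\R^n\setminus S_\infty$ is a null set. Then $\beta<1$. Moreover, there are $x_0\in\R^n$, $t_0\in\R$, $C>0$ and a centred ellipsoid $E$ with $\beta_E=\beta$ such that the following holds for $E(t)=x_0+\sqrt{t+t_0}\,E$. For all large $t$, and up to a null set, the symmetric difference of $S(t)$ and $E(t)$ is contained in
\[
\big\{x\in\R^n\ \big|\ \dist(x,\partial E(t))\le C\,t^{-(n-2)/4}\big\}.
\]
\end{theorem}

\begin{proof}
\textbf{Step 1.} By Lemma \ref{lem:potential} we have $\Delta p=(1-\beta)+(\beta-h)$. The function $\beta-h$ is bounded and compactly supported, so it is the Laplacian of a Newtonian potential $N$ with $|N|\le C(1+|x|)^{2-n}$. The difference $p-N$ has constant Laplacian and at most quadratic growth. By Liouville's theorem it is a polynomial of degree at most two. It is bounded below, and hence
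\begin{equation}\label{eq:pasym}
p(x)=Q(x-x_0)-\beta t_0+N(x)
\end{equation}
for some $x_0$ and $t_0$ and some quadratic form $Q\ge0$ with $\Delta Q=1-\beta$. We translate and rotate the coordinates so that $x_0=0$ and $Q$ is diagonal.

\textbf{Step 2.} We claim that $Q$ is positive definite. Suppose that its rank is $k<n$. If $k\ge1$, apply Lemmas \ref{lem:axes} and \ref{lem:ham} in the $k$ variables on which $Q$ depends. This yields an $\R^n$-potential $\bar u$ with initial values $Q$ which vanishes on an ellipsoidal cylinder about $\ker Q$ whose width grows like $\sqrt t$. If $k=0$, take $\bar u=0$. In both cases $|u-\bar u|\le C_1$ for some constant $C_1$, by \eqref{eq:pasym} and Lemma \ref{lem:comparison}.

Fix $r$ with $r^2>(2n+1)C_1$. For all large $t$ and all $x$ within distance one of $\ker Q$, the function $\bar u$ vanishes on $B_r(x)\times[t-r^2,t]$. Lemma \ref{lem:nondeg} then gives $u(x,t)=0$. By \eqref{eq:recover}, $S(t)$ has infinite measure for almost all large $t$, although it is bounded. This proves the claim, and $\beta=1-\Delta Q<1$ follows.

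\textbf{Step 3.} By Lemma \ref{lem:axes}, $Q=Q_E$ and $\beta=\beta_E$ for an ellipsoid $E$. Extend $u_E$ to $t\le0$ by $u_E=Q-\beta t$. The extension is Lipschitz in $t$ and still solves \eqref{eq:obstacle} with $A=\R^n$. Thus $\bar u(x,t)=u_E(x,t+t_0)$ is an $\R^n$-potential. Since $\lambda(x)\ge(|x|^2-\max_ja_j^2)/4$, it follows from \eqref{eq:hambounds} and \eqref{eq:pasym} that $|p-\bar u(\cdot,0)|\le C(1+|x|)^{2-n}$. By scaling, $e^{t\Delta}|x|^{2-n}\le Ct^{1-n/2}$. Lemma \ref{lem:comparison} therefore yields
\begin{equation}\label{eq:close}
|u(x,t)-\bar u(x,t)|\le C_2\,t^{1-n/2}\qquad\text{for all }x\in\R^n,\ t>0.
\end{equation}

\textbf{Step 4.} Let $t$ be large. We have $u=0$ almost everywhere on $S(t)\times(t,\infty)$, so by continuity $u(\cdot,t)=0$ almost everywhere on $S(t)$. At such a point, \eqref{eq:hambounds} and \eqref{eq:close} give $c\,\dist(x,E(t))^2\le C_2t^{1-n/2}$. This is the required bound on $S(t)\setminus E(t)$.

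Conversely, define $r$ by $r^2=3(2n+1)C_2\,t^{1-n/2}$, and let $x\in E(t)$ with $\dist(x,\partial E(t))>2r$. The boundary of $E(s)$ moves with speed $O(s^{-1/2})$, and $r\to0$ as $t\to\infty$. So for large $t$ we have $B_r(x)\subset E(s)$ for all $s\in[t-2r^2,t]$. On $B_r(x)\times[t-2r^2,t]$, the estimate \eqref{eq:close} then gives $u\le2C_2t^{1-n/2}<r^2/(2n+1)$. By Lemma \ref{lem:nondeg}, $u(x,s)=0$ for all $s\in[t-r^2,t]$. In view of \eqref{eq:recover}, almost every such $x$ belongs to $S(s)$ for some $s\le t$, and hence to $S(t)$.
\end{proof}

\begin{remark}[Morphological instability]
Theorem \ref{thm:largetime} is not a stability statement, and it does not contradict the instability found by Mullins and Sekerka \cite{MullinsSekerka}. It says that a global solution which stays bounded at all times can avoid becoming an ellipsoid only by leaving a set of positive measure unfrozen for ever.
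\end{remark}

\section{Concluding remarks}

We have classified the bounded shape-preserving solutions of the supercooled Stefan problem. Although the free boundary problem \eqref{eq:sim1}--\eqref{eq:sim3} is nonlinear, its solutions are parametrised by the positive solutions of the linear equation $(\Delta_\Sph+2n)f=\chi_\Sigma-\beta$, where $\Sigma$ is the set of directions in which the crystal grows. Ham's ellipsoids are exactly the case $\Sigma=\Sph$. The freedom to choose their eccentricity and orientation reappears for every other frozen cone, as the kernel of this equation.

Some questions lie outside the scope of our proofs. We have neglected surface tension and interface kinetics, and we make no claim about which fjord patterns such effects would select. Theorem \ref{thm:largetime} uses the decay of the Newtonian potential, so it says nothing about the plane. Lastly, it would be natural to extend that theorem to solutions whose frozen region $S_\infty$ is only asymptotic to a cone, with the crystals of Theorem \ref{thm:classification} as candidates for the limit shape.

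\appendix

\section{Comparison theorems}

The following two properties of the parabolic obstacle problem are standard, cf.\ \cite{Caffarelli77}. We include the proofs because our set $A$ is merely measurable. We write $e^{t\Delta}$ for convolution with the heat kernel.

\begin{lemma}[Comparison]\label{lem:comparison}
Let $u_1$ and $u_2$ be $A$-potentials, and suppose that $g=(u_1-u_2)_+(\cdot,0)$ is bounded. Then $(u_1-u_2)_+(\cdot,t)\le e^{t\Delta}g$ for all $t>0$.
\end{lemma}

\begin{proof}
Let $z=u_1-u_2$. Wherever $z>0$ we have $u_1>0$, so that almost everywhere on this set
\[
(\partial_t-\Delta)z=-\chi_A+\chi_A\,\chi_{\{u_2>0\}}\le0 .
\]
Let $G$ be smooth and convex, and zero on $(-\infty,0]$. Then $G'\geq0$ and
\[
(\partial_t-\Delta)G(z)=G'(z)(\partial_t-\Delta)z-G''(z)|\nabla z|^2\le0 .
\]
Letting $G(z)$ tend to $z_+$, we see that $z_+$ is a subsolution of the heat equation in the sense of distributions. It is continuous up to $t=0$ and bounded on strips. The maximum principle for bounded subsolutions, applied to $z_+-e^{t\Delta}g$, gives the claim.
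\end{proof}

\begin{lemma}[Non-degeneracy]\label{lem:nondeg}
Let $u$ be an $A$-potential, let $B_r(x)\setminus A$ be a null set, and let $t>r^2$. If the supremum of $u$ over $B_r(x)\times[t-r^2,t]$ is less than $r^2/(2n+1)$, then $u(x,t)=0$.
\end{lemma}

\begin{proof}
The function
\[
z(y,s)=u(y,s)-\frac{|y-x|^2+t-s}{2n+1}
\]
solves the heat equation in the part of the cylinder where $u>0$. It is non-positive where $u=0$. By assumption it is also non-positive on the parabolic boundary of the cylinder, where $|y-x|^2+t-s\ge r^2$. The maximum principle gives $u(x,t)=z(x,t)\le0$.
\end{proof}

\section{The semi-axes of Ham's ellipsoids}

Here we show that the semi-axes can be chosen to match any prescribed quadratic form. The idea of writing the probabilities of competing events as the gradient of a concave function is familiar from the theory of discrete choice, cf.\ \cite{HotzMiller}.

\begin{lemma}\label{lem:axes}
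Let $n\ge1$, $\beta>0$ and $q_1,\dots,q_n>0$, with $\beta+2\sum_jq_j=1$. Then there are semi-axes $a_1,\dots,a_n$ for which \eqref{eq:ham} gives $Q_E=\sum_jq_jx_j^2$ and $\beta_E=\beta$.
\end{lemma}

\begin{proof}
Let $X_0,\dots,X_n$ be independent positive random variables with
\[
\mathbb P(X_0>\sigma)=e^{-\sigma},\qquad\mathbb P(X_j>\sigma)=(1+4\sigma)^{-1/2}\quad(j\ge1).
\]
Their logarithms are integrable. For $y\in\R^n$ put $y_0=0$ and $a_j^2=e^{y_j}$, and define
\[
\Phi(y)=\mathbb E\min_{0\le j\le n}\,(y_j+\log X_j).
\]
This function is Lipschitz continuous. Almost surely the minimum is attained at a single index, so by dominated convergence $\partial\Phi/\partial y_j$ is the probability that $a_j^2X_j$ is the smallest of $X_0,a_1^2X_1,\dots,a_n^2X_n$. The probability that all of these exceed $\sigma$ is $\rho(\sigma)$, and $a_j^2X_j$ has the density $2(a_j^2+4\sigma)^{-1}\,\mathbb P(a_j^2X_j>\sigma)$. Therefore
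\begin{equation}\label{eq:gradient}
\frac{\partial\Phi}{\partial y_j}=2\int_0^\infty\frac{\rho(\sigma)}{a_j^2+4\sigma}\,d\sigma,\qquad j=1,\dots,n,
\end{equation}
which is twice the coefficient of $x_j^2$ in $Q_E$.

Let $\pi_0=\beta$ and $\pi_j=2q_j$. These positive numbers sum to one, and hence
\[
\Phi(y)-\sum_{j=1}^n\pi_jy_j\le C-\sum_{j=0}^n\pi_j\Big(y_j-\min_{0\le i\le n}y_i\Big)\le C-\Big(\min_j\pi_j\Big)\max_j|y_j| .
\]
So the left-hand side attains its maximum on $\R^n$. At a maximum point, \eqref{eq:gradient} gives $Q_E=\sum_jq_jx_j^2$. Finally, integrating $-\rho'=(1+\Delta m)\rho$ over $(0,\infty)$, we obtain $\beta_E=1-\Delta Q_E=\beta$.
\end{proof}

\end{document}
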